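\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,tmargin=1.1in,bmargin=1.1in,lmargin=1.2in,rmargin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathrm P}}
\def\D{{\mathcal D}}
\def\M{{\mathcal M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\spn}{span}

\title[Almost all groups of deficiency at least two]{Almost all groups of deficiency at least two are free-by-cyclic and residually torsion-free nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a random group with $k$ generators and $m\le k-2$ long relators is free-by-cyclic and residually torsion-free nilpotent, with probability tending to 1. In particular, almost every one-relator group with at least 3 generators is residually a finite $p$-group for every prime $p$. For $m=k-1$ a random group is free-by-solvable, so one-relator groups are generically residually solvable. Both ranges of $m$ are optimal.
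\end{abstract}

\maketitle

\section{Introduction}

Free groups are residually torsion-free nilpotent by a theorem of Magnus, and it is an old problem to decide which one-relator groups share this property or its weaker forms (see \cite[Section 2.7.2]{LN}). Residually rationally solvable one-relator groups were characterized by Linton \cite{Lin1}. For residual nilpotence one has mostly special families, such as the parafree groups of Baumslag \cite{Bau1,Bau2}.

Sapir and \v Spakulov\'a \cite{SS} studied the residual properties of a typical group. They proved that almost every one-relator group with at least 3 generators embeds into an ascending HNN extension of a finitely generated free group. Hence it is coherent, residually finite, and has, for each large enough prime $p$, a subgroup of finite index that is residually a finite $p$-group.

Much more is now known about subgroups of finite index. Random groups with $k$ generators and $m$ relators satisfy $C'(1/6)$, so they are virtually special by Wise \cite{Wise} and Agol \cite{Agol}. Kielak, Kropholler and Wilkes \cite{KKW} proved that for $k\ge m+2$ they embed into virtually free-by-cyclic groups. Donoso-Echenique and Silva \cite{DS} computed the $\ell^2$-Betti numbers for all $k$ and $m$. Together with the theorem of Kielak and Linton \cite{KL}, this shows that a random group is virtually free-by-cyclic whenever $k>m$. The preprint \cite{OAI} asserts that all hyperbolic one-relator groups are virtually special and virtually free-by-cyclic. In this paper we determine when the passage to a subgroup of finite index is unnecessary.

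We use the following model.

{\bf The few-relator model.} Fix $k\ge2$ and $m\ge 1$. For every $n$ fix lengths $n_1,\dots,n_m$ between $n$ and $2n$ (for example, all equal to $n$). A {\em random group} is
$$G=\langle x_1,\dots,x_k\mid R_1,\dots,R_m\rangle,$$
where the $R_i$ are independent and $R_i$ is uniform among cyclically reduced words of length $n_i$. A property holds {\em with high probability} (w.h.p.) if its probability tends to 1 as $n\to\infty$, for every choice of lengths. The number $k-m$ is the {\em deficiency}.

For $m=1$ this is Model CR of \cite{SS}. By \cite[Section 3.1]{SS}, our results then hold in the other two models of that paper as well (non-reduced words and isomorphism classes).

A group is {\em free-by-cyclic} if it maps onto $\Z$ with free kernel, possibly of infinite rank. Our main result is the following.

\begin{theorem}\label{main}
If $k\ge m+2$, then w.h.p.\ a random group $G$ is free-by-cyclic and residually torsion-free nilpotent. Consequently, w.h.p.\ $G$ is residually a finite $p$-group for every prime $p$, is bi-orderable, and is a retract of the mapping torus of an automorphism of a finitely generated free group.
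\end{theorem}

Already for $m=1$ this strengthens the theorem of \cite{SS} in three ways: the endomorphism becomes an automorphism, the word ``virtually'' disappears, and all primes are allowed. In deficiency one a weaker structure survives.

\begin{theorem}\label{defone}
If $k=m+1$, then w.h.p.\ a random group $G$ has normal subgroups $K\le N$ such that $K$ is free, $N/K$ is torsion-free nilpotent, and $G/N\cong\Z$. Consequently, w.h.p.\ $G$ is residually (torsion-free solvable).
\end{theorem}

Thus one-relator groups are generically residually solvable for every $k\ge2$. This answers a question of Kahrobaei, Douglas and Bencs\'ath \cite[Open Problem 2]{KDB}.

Neither range can be extended. If $k\le m+1$, then w.h.p.\ $G$ is non-abelian and has first Betti number at most 1. Its torsion-free nilpotent quotients are then cyclic, so it is not residually torsion-free nilpotent. For $k=m+1$ the probability of being free-by-cyclic is bounded away from 1 \cite{DT,Kud}. If $k\le m$, then w.h.p.\ $G$ is an infinite 2-dimensional group with positive Euler characteristic, so its second $\ell^2$-Betti number is positive. By \cite[Th\'eor\`eme 6.6]{Gab} it is not free-by-solvable.

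Recall that a group is {\em parafree} if it is residually nilpotent and has the same lower central quotients as some free group. Theorem \ref{main} shows that such groups are common.

\begin{corollary}\label{para}
If $k\ge m+2$, then w.h.p.\ $G$ is parafree if and only if its abelianization is torsion-free. If $k\ge3$ and $\rho_n$ is the proportion of reduced words $R$ of length $n$ for which $\langle x_1,\dots,x_k\mid R\rangle$ is parafree and not free, then $(\rho_{n-1}+\rho_n)/2\to1/\zeta(k)$.
\end{corollary}

To prove Theorem \ref{main} we find one map $G\to\Z$ that has both a free kernel and a trivial Alexander polynomial, and apply a criterion of Baumslag \cite{Bau2}. The free kernel comes from a two-sided version of the commutator insertion of \cite{SS,KKW}. The main new step is the triviality of the Alexander polynomial. It uses an inequality of Littlewood--Offord type and the Mahler measure, tools familiar from the study of random polynomials \cite{Kon}. In Theorem \ref{defone} there is no choice of a map onto $\Z$. We show instead that the Alexander polynomial has almost the largest possible degree. This allows us to apply the Novikov ring method of Fisher \cite{Fis} and Fisher and Klinge \cite{FK} inside a free subgroup, without knowing any residual property of $G$ in advance.

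\section{Maps onto $\Z$ with free kernel}

\subsection{Heights}

Let $G=\langle x_1,\dots,x_k\mid R_1,\dots,R_m\rangle$ with $k>m$, and let $\Xi$ be the $m\times k$ matrix of exponent sums of the relators. A {\em character} is an epimorphism $\phi\colon G\to\Z$. We identify it with the primitive integer vector $(\phi_1,\dots,\phi_k)\in\ker\Xi$, where $\phi_j=\phi(x_j)$, and put $\|\phi\|=\max|\phi_j|$.

View $R_i$ as a labeled circle whose vertices correspond to the proper prefixes of $R_i$. The {\em height} of a vertex is the value of $\phi$ on the prefix. Extend the height linearly over the edges. Let $h_i^+$ and $h_i^-$ be its maximum and minimum on $R_i$, and let $h_i=h_i^+-h_i^-$.

The next definition is a special case of the minimum and maximum conditions of \cite{KKW}. The lemma after it extends the easy direction of Brown's criterion \cite{Bro}.

\begin{definition}
A character is {\em good} if for every $i$ the circle $R_i$ has exactly one highest point and exactly one lowest point, and at each of these two vertices one adjacent edge is labeled by $x_i^{\pm1}$ and the other by $x_{m+1}^{\pm1}$.
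\end{definition}

\begin{lemma}\label{free}
The kernel of a good character is free.
\end{lemma}

\begin{proof}
Let $X$ be the infinite cyclic cover of the presentation complex with fundamental group $\ker\phi$. Its vertex set is $\Z$. Exhaust $X$ by the full subcomplexes on the intervals $[0,0]$, $[0,1]$, $[-1,1]$, $[-1,2],\dots$. Each step adds one vertex $v$. Every new 2-cell has $v$ as its highest vertex, or every new 2-cell has $v$ as its lowest vertex. So at most one lift of each $R_i$ is added. The boundary of this lift passes through $v$ once and contains exactly two new edges, labeled by $x_i$ and $x_{m+1}$. The first of them is traversed once and lies on no other 2-cell added so far.

Let $\Gamma$ be the 1-skeleton of $X$ without the interiors of all these distinguished edges. Then $X$ is obtained from the graph $\Gamma$ by a sequence of elementary expansions. Hence $X$ is homotopy equivalent to $\Gamma$.
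\end{proof}

\subsection{Residual nilpotence}

Let $J(t)$ be the $m\times k$ matrix obtained from the Fox derivatives $\partial R_i/\partial x_j$ by the substitution $x_j\mapsto t^{\phi_j}$. It is the matrix of the boundary map $C_2(X)\to C_1(X)$, and $J(1)=\Xi$. Put $\Lambda=\Q[t^{\pm1}]$. The following is a special case of \cite[Theorem 6]{Bau2}. We include a proof.

\begin{lemma}\label{rtfn}
Suppose that $N=\ker\phi$ is free and that $J(\alpha)$ has rank $m$ for every $\alpha\in\C^*$. Then $G$ is residually torsion-free nilpotent.
\end{lemma}

\begin{proof}
The maximal minors of $J$ generate the unit ideal of the principal ideal domain $\Lambda$. So $\Lambda^k/\Lambda^mJ$ is a free module of finite rank, and so is its submodule $V=H_1(N;\Q)$. Write $G=N\rtimes\langle t\rangle$ and choose $g_1,\dots,g_d\in N$ whose classes form a $\Lambda$-basis of $V$. The classes $v_{j,p}$ of the elements $t^pg_jt^{-p}$ form a $\Q$-basis of $V$.

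Let $I$ be the augmentation ideal of $\Q N$, and let $T_c(V)$ be the tensor algebra of $V$ modulo the terms of degree greater than $c$. Since $N$ is free, $I^e/I^{e+1}\cong V^{\otimes e}$ for all $e$. Therefore $v_{j,p}\mapsto t^pg_jt^{-p}-1$ defines an isomorphism $T_c(V)\to\Q N/I^{c+1}$. Under it, conjugation by $t$ corresponds to the automorphism induced by multiplication by $t$ on $V$.

Let $G$ act on this algebra, $N$ by left multiplication and $t$ by conjugation. The action descends to the finite-dimensional algebra $T_c(V_s)$, where $V_s=V/(t-1)^sV$. On each graded piece $V_s^{\otimes e}$ the group $N$ acts trivially and $t$ acts unipotently. So the image of $G$ is a group of unitriangular rational matrices in a suitable basis, and it is torsion-free nilpotent.

If $1\ne g\in N$, then $g\ne1$ in $T_c(V)$ for some $c$ by Magnus's theorem. Since $\bigcap_s(t-1)^sV=0$, also $g\ne1$ in $T_c(V_s)$ for large $s$, so $g$ acts non-trivially. Elements outside $N$ survive in $\Z$.
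\end{proof}

\section{Random words}

\subsection{Preliminaries}\label{prelim}

Let $k>m$. The word $R_i$ traces a path in $\Z^k$. Parametrize it by $[0,1]$ and divide it by $\sqrt{n_i}$. By Donsker's theorem for cyclically reduced words \cite[Section 3.1]{SS}, these $m$ paths converge in distribution to independent Brownian motions $B_1,\dots,B_m$ in $\R^k$ with scalar covariance. By Skorokhod's representation theorem we may assume that the convergence is almost sure and uniform.

Let $\Xi_\infty$ be the Gaussian matrix with rows $B_i(1)$. It is the limit of $\Xi$ with rescaled rows, so w.h.p.\ all $m\times m$ minors of $\Xi$ are non-zero. The Brownian bridges $\beta_i(s)=B_i(s)-sB_i(1)$ are independent of $\Xi_\infty$, and $w\cdot B_i=w\cdot\beta_i$ for $w\in\ker\Xi_\infty$.

\begin{lemma}\label{bridge}
Let $\beta$ be a Brownian bridge in $\R^k$ and let $w\ne0$. Almost surely $w\cdot\beta$ attains each of its two extreme values at a single time, which lies in $(0,1)$. If $w$ and $w'$ are linearly independent, then almost surely $w\cdot\beta$ and $w'\cdot\beta$ have no common extreme time.
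\end{lemma}

\begin{proof}
The first statement is classical. Let $\beta'$ be the projection of $\beta$ to the plane spanned by $w$ and $w'$. If $s$ is a common extreme time, then for rational $T\in(s,1)$ the convex hull of $\beta'([0,T])$ has two supporting lines at $\beta'(s)$. The law of $\beta'$ on $[0,T]$ is absolutely continuous with respect to Wiener measure. But the convex hull of a planar Brownian path has $C^1$ boundary almost surely \cite{CHM}.
\end{proof}

We also need an inequality of Hal\'asz type \cite{Hal}; compare \cite{FJZ}.

\begin{lemma}\label{LO}
Let $v_{u,l}$ ($1\le u\le M$, $1\le l\le r$) be elements of a torsion-free abelian group such that $v_{u,1},\dots,v_{u,r}$ are linearly independent for each $u$. Let $\epsilon_{u,l}$ be independent and uniform in $\{0,1\}$. Then $\sum\epsilon_{u,l}v_{u,l}$ takes each value with probability at most $M^{-r/2}$.
\end{lemma}

\begin{proof}
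We may assume that the group is $\Z^d$. By Fourier inversion and H\"older's inequality, the probability is at most
$$\int_{(\R/\Z)^d}\prod_{u,l}|\cos(\pi\,\theta\cdot v_{u,l})|\,d\theta\le\prod_u\Big(\int_{(\R/\Z)^d}\prod_l|\cos(\pi\,\theta\cdot v_{u,l})|^M\,d\theta\Big)^{1/M}.$$
For each $u$ the map $\theta\mapsto(\theta\cdot v_{u,l})_l$ is an epimorphism onto $(\R/\Z)^r$, so it preserves Haar measure. Hence the right side equals $(\int_{-1/2}^{1/2}\cos^M(\pi s)\,ds)^r$. The last integral is at most $\int_\R e^{-M\pi^2s^2/2}\,ds<M^{-1/2}$.
\end{proof}

\subsection{Good characters}

For the rest of this section, except in Subsection \ref{sw}, assume $k\ge m+2$. Suppose that all $m\times m$ minors of $\Xi$ are non-zero. For $l=1,2,\dots$ let $w^{(l)}$ be the unique vector in $\ker\Xi$ whose last $k-m$ coordinates are $(1,l,0,\dots,0)$. Let $\phi^{(l)}$ be the character that is a positive multiple of $w^{(l)}$. It depends only on $\Xi$, and for fixed $l$ Cramer's rule gives $\|\phi^{(l)}\|=O(n^m)$.

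\begin{lemma}\label{good}
For every $L$,
$$\limsup_{n\to\infty}\P\big(\text{none of }\phi^{(1)},\dots,\phi^{(L)}\text{ is good}\big)\le(2k-1)^{8m}/L.$$
\end{lemma}

\begin{proof}
Call a tuple of relators {\em separated} if all $m\times m$ minors of $\Xi$ are non-zero and for all distinct $l,l'\le L$ the following hold.
\begin{itemize}
\item The first $m+1$ coordinates of $\phi^{(l)}$ are non-zero.
\item If a vertex of $R_i$ is highest or lowest for $\phi^{(l)}$, then its $\phi^{(l')}$-height differs by more than $2\|\phi^{(l')}\|$ from both extreme $\phi^{(l')}$-heights on $R_i$.
\end{itemize}
We may assume $L\ge2$. In the coupling of Subsection \ref{prelim}, the $w^{(l)}$ converge to pairwise non-parallel vectors $w^{(l)}_\infty$ determined by $\Xi_\infty$. By Cramer's rule their first $m+1$ coordinates are almost surely non-zero. If the second condition failed for infinitely many $n$, a limit of the offending times would be a common extreme time of some $w_\infty^{(l)}\cdot\beta_i$ and $w_\infty^{(l')}\cdot\beta_i$. Lemma \ref{bridge}, applied conditionally on $\Xi_\infty$, excludes this. So the tuple is separated w.h.p.

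Let $\mathcal B$ be the set of separated tuples for which none of the $L$ characters is good. For $l\le L$ define a map $\tau_l$ on $\mathcal B$ as follows. For each $i$ choose $y=x_i^{\pm1}$ and $z=x_{m+1}^{\pm1}$ on which $\phi^{(l)}$ is positive. Insert $yzy^{-1}z^{-1}$ at the first $\phi^{(l)}$-highest vertex of $R_i$, and insert $y^{-1}z^{-1}yz$ at the first $\phi^{(l)}$-lowest vertex. These vertices are distinct, because $R_i$ involves one of $x_1,\dots,x_m$. The letter entering a highest vertex has $\phi^{(l)}\ge0$ and the letter leaving it has $\phi^{(l)}\le0$, and the opposite holds at a lowest vertex. So the new words are cyclically reduced. Their lengths are $n_i+8$.

The insertions do not change $\Xi$, the characters, or the heights of the old vertices. The midpoints of the two inserted words are now the only $\phi^{(l)}$-extreme points of the $i$-th relator. Hence $\phi^{(l)}$ has become good, and $\tau_l$ is injective. For $l'\ne l$, separation shows that the $\phi^{(l')}$-extreme points and their adjacent edges are unchanged, so $\phi^{(l')}$ is still not good. Therefore the sets $\tau_l(\mathcal B)$ are pairwise disjoint.

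There are $(1+o(1))(2k-1)^n$ cyclically reduced words of length $n$. So $L|\mathcal B|\le(1+o(1))\prod_i(2k-1)^{n_i+8}$, and the lemma follows.
\end{proof}

\subsection{Switches}\label{sw}

Fix $i\le m$, an integer $r\ge1$, and indices $a,b,c\le k$ with $a\ne b$. Cut $R_i$ into consecutive blocks of length $3r+1$, ignoring the remainder. A block is {\em active} if it has the form
$$x_c\,s_1\,x_c\,s_2\cdots x_c\,s_r\,x_c,\qquad s_1,\dots,s_r\in\{x_ax_b,\ x_bx_a\}.$$
The subwords $s_l$ of active blocks are called {\em switches}. To {\em flip} a switch is to exchange its two letters. A flip keeps the word cyclically reduced and changes neither $\Xi$ nor the set of active blocks. So flips divide the tuples of relators into {\em classes}. Conditionally on a class, the states of the switches are independent and uniform. Call a class {\em dense} if every subword of $R_i$ of length $\lceil\log^2n\rceil$ contains an active block.

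\begin{lemma}\label{dense}
The class of a random tuple is dense w.h.p.
\end{lemma}

\begin{proof}
The letters of a uniform reduced word form a Markov chain in which any letter can be reached from any letter in two steps. So there is $\eta>0$ such that each block is active with probability at least $\eta$, conditionally on all earlier blocks except the adjacent one. Looking at every second block, we see that a given subword of length $\lceil\log^2n\rceil$ has no active block with probability $O(e^{-\eta'\log^2n})$ for some $\eta'>0$. Sum this over the at most $2n$ subwords. Finally, the proportion of reduced words that are cyclically reduced is bounded away from 0.
\end{proof}

Let $\phi$ be a character. The {\em height} of a switch is the height of its initial vertex. It is constant on the class. Let $e_1,\dots,e_k$ be the standard basis. By the definition of Fox derivatives, replacing $x_ax_b$ by $x_bx_a$ at height $p$ adds to the $i$-th row $J_i(t)$ of $J(t)$ the vector
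\begin{equation}\label{flip}
t^pQ_{ab}(t),\qquad\text{where}\quad Q_{ab}(t)=(t^{\phi_b}-1)e_a-(t^{\phi_a}-1)e_b.
\end{equation}

\subsection{The Alexander polynomial}

\begin{lemma}\label{alex}
Let $k\ge m+2$, fix $l$, and let $\phi=\phi^{(l)}$. Then w.h.p.\ $J(\alpha)$ has rank $m$ for every $\alpha\in\C^*$.
\end{lemma}

\begin{proof}
We assume throughout that all $m\times m$ minors of $\Xi$ are non-zero. Put $r=4m+5$. Let $U_i(\alpha)\subset\C^k$ be the span of the rows of $J(\alpha)$ other than the $i$-th.

Suppose that $J(\alpha)$ has rank less than $m$. Then $\alpha$ is algebraic, $\alpha\ne1$, and $J_i(\alpha)\in U_i(\alpha)$ for some $i$. Since $\phi$ is primitive, the vector $(\alpha^{\phi_j}-1)_j$ is non-zero. The vectors $Q_{ab}(\alpha)$ span its annihilator, which has dimension $k-1>\dim U_i(\alpha)$. So $Q_{ab}(\alpha)\notin U_i(\alpha)$ for some $a\ne b$.

Put $\omega_c=\alpha^{\phi_a+\phi_b+\phi_c}$ for $c\le k$. Then $\alpha^{3\phi_c}=\omega_c^3\omega_a^{-1}\omega_b^{-1}$ for all $c$, so $\alpha^3\in\Q(\omega_1,\dots,\omega_k)$. Hence either some $\omega_c$ has degree at least $r$ over $\Q$, or $\alpha$ has degree at most $3r^k$. It therefore suffices to show, for fixed $i,a,b,c$, that w.h.p.\ no $\alpha\in\C^*$ satisfies the following three conditions:
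\begin{enumerate}
\item[(i)] $J_i(\alpha)\in U_i(\alpha)$;
\item[(ii)] $Q_{ab}(\alpha)\notin U_i(\alpha)$;
\item[(iii)] $\omega_c$ has degree at least $r$, or $\alpha$ has degree at most $3r^k$.
\end{enumerate}

Condition on a dense class for the parameters $i,r,a,b,c$. For large $n$ it has $M\ge\sqrt n$ active blocks. The character $\phi$ and conditions (ii), (iii) do not depend on the states of the switches. Since $k\ge m+2$, there is an $m\times m$ minor $D(t)$ of $J(t)$ avoiding the columns $a$ and $b$. By \eqref{flip} it does not depend on the switches either. It is non-zero because $D(1)\ne0$, and every $\alpha$ satisfying (i) is a root of it.

All heights are $O(n^{m+1})$, so $D$ has $O(n^{m+1})$ roots in $\C^*$. We claim that only $O(\log n)$ of them have degree at most $3r^k$. The sum of the absolute values of the coefficients of $D$ is at most $(2n)^m$, and this bounds its Mahler measure. The Mahler measure is multiplicative and is at least 1 on non-zero integer polynomials. Only finitely many integer polynomials of degree at most $3r^k$ have measure less than 2. So $D$ has at most $O(1)+m\log_2(2n)$ distinct irreducible factors of such degree, which proves the claim.

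Now fix a root $\alpha$ satisfying (ii). Choose a linear functional that vanishes on $U_i(\alpha)$ and equals 1 on $Q_{ab}(\alpha)$. Applying it to $J_i(\alpha)$ and using \eqref{flip}, we see that (i) prescribes the value of
$$\sum_{u=1}^M\sum_{j=1}^r\epsilon_{u,j}\,\alpha^{p_u}\omega_c^{\,j-1}.$$
Here $p_u$ is the height of the first switch of the $u$-th active block, and the $\epsilon_{u,j}\in\{0,1\}$ are the states of the switches. If $\omega_c$ has degree at least $r$, then Lemma \ref{LO} bounds the probability of (i) by $M^{-r/2}\le n^{-r/4}$. In any case the coefficients are non-zero, so the same lemma with groups of size one bounds it by $n^{-1/4}$. The total probability is therefore at most
$$O(n^{m+1})\,n^{-r/4}+O(\log n)\,n^{-1/4}=O(n^{-1/4}\log n),$$
uniformly over dense classes. Lemma \ref{dense} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $L$. W.h.p.\ the conclusion of Lemma \ref{alex} holds for all of $\phi^{(1)},\dots,\phi^{(L)}$. If one of these characters is good, then $G$ is free-by-cyclic by Lemma \ref{free} and residually torsion-free nilpotent by Lemma \ref{rtfn}. By Lemma \ref{good}, the upper limit of the probability of failure is at most $(2k-1)^{8m}/L$. Since $L$ is arbitrary, it is 0.

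Finitely generated torsion-free nilpotent groups are bi-orderable and are residually finite $p$-groups for every $p$ \cite{Gru}. So $G$ has both properties. By Linton's theorem \cite{Lin2}, every finitely generated free-by-cyclic group is a retract of a (finitely generated free)-by-cyclic group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{para}]
A parafree group has torsion-free abelianization. Conversely, w.h.p.\ $\Xi$ has rank $m$, so $H_2(G;\Z)=0$. If $H_1(G;\Z)$ is torsion-free, some map from a free group to $G$ induces an isomorphism on $H_1$. By Stallings' theorem \cite{Sta} it induces isomorphisms on all lower central quotients. Theorem \ref{main} then shows that $G$ is parafree.

The cyclic reduction of a uniform reduced word of length $n$ has length at least $n/2$ with probability tending to 1, and it is uniform given its length. So the first statement applies to reduced words. For $R\notin[F_k,F_k]$, the abelianization of $\langle x_1,\dots,x_k\mid R\rangle$ is torsion-free exactly when the image of $R$ in $\Z^k$ is primitive. The proportion of such words, averaged over the lengths $n-1$ and $n$, tends to $1/\zeta(k)$ \cite{KRSS}. Finally, the group is free only if $R$ is trivial or belongs to a basis of $F_k$ \cite[Proposition II.5.10]{LS}, and the proportion of such words tends to 0 \cite{BV}.
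\end{proof}

\section{What happens in deficiency one? Open questions}

Now let $k=m+1$. For a non-zero Laurent polynomial $f$, or a vector of such polynomials, let $\deg f$ and $\ord f$ be the largest and smallest exponents that occur, and put $\spn f=\deg f-\ord f$. For a group $N$ let $\gamma_cN$ be its lower central series, and let $N_c$ be the set of elements with a positive power in $\gamma_cN$. Then $N_c$ is a characteristic subgroup and $N/N_c$ is torsion-free nilpotent.

\subsection{Linear equations over a free group}

The division ring in the next lemma goes back to \cite{EL}. The use of all sign choices follows \cite{Fis,FK}.

\begin{lemma}\label{solve}
Let $S$ be a free group of finite rank at least 2. There is a division ring $\D\supset\Q S$ such that the following hold for all matrices $A,E$ over $\Q S$.
\begin{enumerate}
\item[(a)] The rank of $A$ over $\D$ is at least the rank of its image under the augmentation $\Q S\to\Q$.
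\item[(b)] Suppose that $AB=E$ for some matrix $B$ over $\D$. Then for all large $c$, every $\Q S$-module $\M$ coinduced from $\gamma_cS$, and every column $f$ over $\M$, there is a column $g$ over $\M$ with $Ag=Ef$.
\end{enumerate}
\end{lemma}

\begin{proof}
Refine the lower central series of $S$ to a central series $S=H_0>H_1>\cdots$ with infinite cyclic factors. It has trivial intersection. Let $s_e$ generate $H_{e-1}$ modulo $H_e$. Every element of $\Gamma_e=S/H_e$ has a unique form $s_1^{u_1}\cdots s_e^{u_e}$. For a sequence of signs $\sigma=(\sigma_1,\sigma_2,\dots)$, order $\Gamma_e$ lexicographically by $(\sigma_1u_1,\dots,\sigma_eu_e)$. This order is bi-invariant.

Let $\D_{\sigma,e}$ be the set of formal rational combinations of elements of $S$ whose support meets each coset of $H_e$ in a finite set and has well-ordered image in $\Gamma_e$. By Neumann's lemmas on well-ordered sets \cite{Neu}, this is a ring, and $\sum_jy^j$ is defined in it whenever $y$ is supported on positive cosets. Clearly $\D_{\sigma,e}\subset\D_{\sigma,e+1}$. If $0\ne x\in\D_{\sigma,e}$, then for large $e'$ the lowest coset of $H_{e'}$ meeting the support of $x$ meets it in a single element. So $x$ is invertible in $\D_{\sigma,e'}$. Thus $\D_\sigma=\bigcup_e\D_{\sigma,e}$ is a division ring.

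Bring $A$ to diagonal form with entries 0 and 1 by invertible matrices over $\D_\sigma$. These matrices and their inverses lie over $\D_{\sigma,e}$ for all large $e$. That ring maps to the Malcev--Neumann division ring of $\Gamma_e$, which contains the Ore field of fractions of $\Q\Gamma_e$. Hence the rank of $A$ over $\D_\sigma$ equals its rank over this Ore field for all large $e$. In particular, it does not depend on $\sigma$. Let $\D$ be any one of the $\D_\sigma$.

The powers of the augmentation ideal of $\Q\Gamma_e$ intersect in 0 \cite{Jen}. So a square matrix over $\Q\Gamma_e$ with invertible augmentation has zero kernel, and is invertible over the Ore field. This proves (a).

In (b), the matrices $A$ and $(A\mid E)$ have equal ranks. So for every $\sigma$ there is a solution $B_\sigma$ over some $\D_{\sigma,e}$. This ring depends only on $\sigma_1,\dots,\sigma_e$. By compactness of the space of sign sequences, one value of $e$ works for all $\sigma$.

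Take any $c$ with $\gamma_cS\le H_e$. Then $\M$ is also coinduced from $H_e$, so $\M=\prod_{\gamma\in\Gamma_e}\M_\gamma$, where $S$ permutes the factors by left translation. The elements with $\sigma$-well-ordered support form a module over $\D_{\sigma,e}$. The $2^e$ orthants $\{\sigma_1u_1\ge0,\dots,\sigma_eu_e\ge0\}$ cover $\Gamma_e$, and each is well-ordered in its own order. So $f$ is a finite sum $\sum f_\sigma$ in which $f_\sigma$ has $\sigma$-well-ordered support. Take $g=\sum B_\sigma f_\sigma$.
\end{proof}

\subsection{A criterion for being free-by-solvable}

\begin{theorem}\label{crit}
Let $G=\langle x_1,\dots,x_{m+1}\mid R_1,\dots,R_m\rangle$ be torsion-free. Let $\phi$ be a character whose kernel $N$ has finite-dimensional $H_1(N;\Q)$. Put
$$h=\min_i h_i,\qquad\delta=h_1+\dots+h_m-\dim H_1(N;\Q).$$
Suppose that $h\ge4\delta+2$ and that, for every $i$,
\begin{itemize}
\item the points of $R_i$ of height at least $h_i^+-\delta$ lie in one arc on which the height is at least $h_i^+-h/2$;
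\item the points of $R_i$ of height at most $h_i^-+\delta$ lie in one arc on which the height is at most $h_i^-+h/2$.
\end{itemize}
Then $N_c$ is free for all large $c$.
\end{theorem}

\begin{proof}
{\em Step 1: a presentation of $N$.} Invert some generators so that all $\phi_j\ge0$. Then run the Euclidean algorithm, replacing a basis element $x$ by $x'^{-1}x$ whenever another basis element $x'$ has $\phi(x)\ge\phi(x')>0$. We get a basis $t,y_1,\dots,y_m$ with $\phi(t)=1$ and $\phi(y_j)=0$, in which each $x_j$ or its inverse is a positive word.

Substitute these words into $R_i$ without cancelling, and rewrite the result in the letters $y_{j,q}=t^qy_jt^{-q}$. By positivity, the indices $q$ of the successive letters are the heights of successive points of the circle $R_i$. Let $R_{i,p}$ be the rewritten word with all indices increased by $p-h_i^+$. Its indices lie in $[p-h_i,p]$, and
$$N=\langle\, y_{j,q}\mid R_{i,p}\,\rangle\qquad(i,j\le m,\ \ p,q\in\Z).$$

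Let $Y$ be the complex of this presentation. The boundary map $C_2(Y;\Q)\to C_1(Y;\Q)$ is given by an $m\times m$ matrix $W$ over $\Lambda$ whose $i$-th row has exponents in $[h_i^-,h_i^+]$. Its cokernel is $H_1(N;\Q)$. So $\Delta=\det W$ is non-zero, $H_2(N;\Q)=0$, and $\spn\Delta=\sum h_i-\delta$. In particular $\delta\ge0$ and
\begin{equation}\label{deg}
\deg\Delta\ge\textstyle\sum h_i^+-\delta.
\end{equation}

{\em Step 2: a free subgroup.} Let $z=uW$, where $u\in\Lambda^m$ and $u_i\ne0$. By Cramer's rule, $u_i\Delta$ is a sum of products of entries of $z$ with cofactors omitting the $i$-th row. So $\spn\Delta\le\spn z+\sum_{j\ne i}h_j$, and
$$\spn z\ge h-\delta>\delta+h/2.$$
Let $S$ be the free group on the letters $y_{j,q}$ with $-\delta-h/2\le q\le0$. The last inequality shows that $S\to N$ is injective on $H_1(\cdot\,;\Q)$.

Stallings' rational theorem \cite[Section 7]{Sta} says that a homomorphism $S'\to N$ that is bijective on $H_1(\cdot\,;\Q)$ and surjective on $H_2(\cdot\,;\Q)$ induces embeddings $S'/S'_c\to N/N_c$. Apply it to a free product $S'$ of $S$ with a suitable free group. We conclude that the preimage of $N_c$ in $S$ is $\gamma_cS$. Hence $S$ embeds in $N$, and $S\cap N_c=\gamma_cS$. By Mackey's formula, a $\Q N$-module coinduced from $N_c$ restricts to a $\Q S$-module coinduced from $\gamma_cS$.

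{\em Step 3: solving at one level.} We use cellular cochains of $Y$ with coefficients in a $\Q N$-module $\M$. Thus a 1-cochain $g$ is any function from the generators to $\M$, and
$$dg(R_{i,p})=\sum_{j,q}\frac{\partial R_{i,p}}{\partial y_{j,q}}\,g(y_{j,q}).$$
We claim that the following holds for all large $c$.

\begin{itemize}
\item[$(*)$] For every $\M$ coinduced from $N_c$, every $v\in\Z$ and all $f_1,\dots,f_m\in\M$, there is a 1-cochain $g$, supported on the letters with indices in $[v-\delta,v]$, such that $dg(R_{i,v})=f_i$ and $dg(R_{i,p})=0$ for all $i$ and all $p<v$.
\end{itemize}

Conjugation by $t$ shifts the indices and preserves $N_c$, so it is enough to prove $(*)$ for one value of $v$. A cyclic shift of a relator multiplies its Fox derivatives on the left by an element of $N$, which does not affect $(*)$. So, by the first assumption on arcs, we may suppose that all letters of $R_{i,p}$ with index at least $p-\delta$ lie in a prefix whose indices are all at least $p-h/2$. Then $\partial R_{i,p}/\partial y_{j,q}\in\Z S$ whenever $-\delta\le p,q\le0$.

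For $-\delta\le v\le0$ let $A_v$ be the square matrix of these derivatives, with rows $(i,p)$ and columns $(j,q)$ such that $-\delta\le p,q\le v$. Multiplying the $i$-th row of $W$ by $t^{-h_i^+}$ gives a matrix $W'$ over $\Q[s]$, where $s=t^{-1}$. By \eqref{deg}, its determinant vanishes at $s=0$ to order at most $\delta$. So its cokernel over $\Q[[s]]$ has dimension at most $\delta$. The augmentation of $A_v$ is the matrix of the action of $W'$ on $(\Q[s]/s^{v+\delta+1})^m$. Hence it has corank at most $\delta$. By Lemma \ref{solve}(a), the left kernel $Z_v$ of $A_v$ over $\D$ has dimension at most $\delta$.

The entries with $q>p$ vanish, so extension by zero gives inclusions
$$0=Z_{-\delta-1}\subset Z_{-\delta}\subset\dots\subset Z_0.$$
There are $\delta+1$ inclusions, so $Z_{v-1}=Z_v$ for some $v$. Let $E$ be the matrix whose $m$ columns are the unit vectors at the rows $(i,v)$. Every vector of $Z_v$ annihilates $E$, so $A_vB=E$ is solvable over $\D$. By Step 2 and Lemma \ref{solve}(b), for large $c$ we can solve $A_vg=Ef$ over $\M$. Extend $g$ by zero to the other letters. The relators $R_{i,p}$ with $p<-\delta$ contain no letter from the support of $g$. This proves $(*)$.

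{\em Step 4: all levels.} Let $\M$ be coinduced from $N_c$, and let $f$ be a 2-cochain that vanishes on $R_{i,p}$ for $p<p_0$. Using $(*)$ for $v=p_0,p_0+1,\dots$, choose cochains $g_v$ so that $d(g_{p_0}+\dots+g_v)$ agrees with $f$ on all $R_{i,p}$ with $p\le v$. Each letter lies in the support of at most $\delta+1$ of them. So $g=\sum g_v$ is defined, and $dg=f$.

Now reverse the signs of all indices and use the second assumption on arcs. The same argument shows that, for large $c$, a 2-cochain vanishing on $R_{i,p}$ for all large $p$ is a coboundary. Every 2-cochain is a sum of one cochain of each kind. Hence $H^2(Y;\M)=0$, and so its subgroup $H^2(N;\M)$ is 0.

By Shapiro's lemma, $H^2(N_c;P)=0$ for every $\Q N_c$-module $P$. So $N_c$ has rational cohomological dimension at most 1. By Dunwoody's theorem \cite{Dun} it acts on a tree with finite stabilizers. Being torsion-free, it is free.
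\end{proof}

\subsection{Random groups of deficiency one}

W.h.p.\ all $m\times m$ minors of $\Xi$ are non-zero, and there is a unique character $\phi$ with $\phi_k>0$. Let $N$ and $\delta$ be as in Theorem \ref{crit}.

\begin{lemma}\label{defect}
W.h.p.\ $H_1(N;\Q)$ is finite-dimensional and $\delta\le(2m+1)n^{1/3}\|\phi\|$.
\end{lemma}

\begin{proof}
Put $\lambda=n^{1/3}\|\phi\|$. Let $D_i(t)$ be the minor of $J(t)$ on the first $i$ rows and columns, with $D_0=1$. We show by induction on $i$ that w.h.p.\ $D_i\ne0$ and
\begin{equation}\label{ind}
\deg D_i\ge\deg D_{i-1}+h_i^+-\lambda,\qquad\ord D_i\le\ord D_{i-1}+h_i^-+\lambda.
\end{equation}
Use the switches in $R_i$ with $r=1$ and $(a,b,c)=(i,k,k)$, and condition on a dense class with $D_{i-1}\ne0$. By \eqref{flip}, a flip at height $p$ changes $D_i$ by $\pm t^p(t^{\phi_k}-1)D_{i-1}$.

Take the $M=\lceil n^{1/4}\rceil$ highest switches, let $p_0$ be the least of their heights, and fix the states of all other switches. For large $n$, every word in the class has $M$ switches within $n^{1/3}$ letters of a highest vertex. So $p_0\ge h_i^+-\lambda$. Consider the quotient of the abelian group $\Z[t^{\pm1}]$ by the monomials of degree less than $p_0+\deg D_{i-1}$. The $M$ increments are non-zero in this quotient. By Lemma \ref{LO}, $D_i$ vanishes there with probability at most $M^{-1/2}$. This gives the first inequality in \eqref{ind}. The $M$ lowest switches give the second. Summing over $i$, we get $\spn D_m\ge\sum h_i-2m\lambda$.

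Let $C=\Lambda^k/\Lambda^mJ$. Then $H_1(N;\Q)$ is the kernel of the map $C\to\Lambda$ given by $e_j\mapsto t^{\phi_j}-1$. This map has image $(t-1)\Lambda$ and is injective on $\Lambda e_k$. So the sequence
$$0\to H_1(N;\Q)\to C/\Lambda e_k\to(t-1)\Lambda/(t^{\phi_k}-1)\Lambda\to0$$
is exact. Hence $\dim H_1(N;\Q)=\spn D_m-\phi_k+1$, and $\delta\le2m\lambda+\|\phi\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defone}]
W.h.p.\ the relators satisfy $C'(1/6)$ and are not proper powers \cite{AO}, so $G$ is torsion-free. In the coupling of Subsection \ref{prelim}, the height function of $R_i$ divided by $\|\phi\|\sqrt{n_i}$ converges uniformly to $w\cdot\beta_i$, where $w\ne0$ is determined by $\Xi_\infty$. So almost surely $\liminf h/(\|\phi\|\sqrt n)>0$.

Put $\delta'=(2m+1)n^{1/3}\|\phi\|$. By Lemma \ref{bridge}, the times at which the height is at least $h_i^+-\delta'$ lie in intervals shrinking to a point. On these intervals the height varies by $o(\|\phi\|\sqrt n)$. The same holds near the minimum. Thus w.h.p.\ the inequality and the two conditions on arcs in Theorem \ref{crit} hold with $\delta'$ in place of $\delta$. By Lemma \ref{defect} they hold with $\delta$ as well.

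Take $K=N_c$ with $c$ large. The terms of the derived series of the free group $K$ are normal in $G$ and intersect trivially. The quotients of $G$ by them are torsion-free and solvable.
\end{proof}

\subsection{Open questions}

Our proofs use Donsker's theorem and give no rate of convergence.

\begin{question}
For $k\ge m+2$, how fast does the probability that $G$ is not free-by-cyclic tend to 0? How fast does the probability that $G$ is not residually torsion-free nilpotent tend to 0?
\end{question}

The solvable quotients produced in Theorem \ref{defone} are infinite, and we do not know whether they are residually finite.

\begin{question}
Is a random group of deficiency one residually (finite solvable) w.h.p.?
\end{question}

\end{document}
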